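\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\kk{\mathbf{k}}
\DeclareMathOperator\Loc{Loc}
\DeclareMathOperator\trdeg{trdeg}
\DeclareMathOperator\GL{GL}

\begin{document}

\title[Rational subvarieties of hypersurfaces]{Thresholds for rational subvarieties of smooth hypersurfaces in positive characteristic}
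\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar has conjectured that many rationally connected varieties contain no rational surface, and hypersurfaces are the usual testing ground for this conjecture. We study the problem for smooth hypersurfaces in characteristic $p>0$, allowing arbitrary inseparable parametrizations.

Let $X\subset\PP^n$ be defined by $F(x,x^q)=0$, where $F$ is a general form of bidegree $(a,a)$ and $q$ is a large power of $p$. We determine, up to constant factors, the value of $n$ at which\\
(1) $X$ becomes rationally connected: it is $a^3$;\\
(2) $X$ acquires a unirational subvariety of dimension $d$: it is $a^{2d}$.

As a consequence, in every positive characteristic and every sufficiently large dimension there is a smooth rationally connected hypersurface whose rational curves have bounded degree and which contains no rational surface. These hypersurfaces are of general type, and the conjecture over $\CC$ is not settled here.
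\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine, for a natural class of smooth hypersurfaces in positive characteristic, how many variables are needed before rational subvarieties of a given dimension appear.

\subsection{Rational surfaces on hypersurfaces}
A smooth complex hypersurface in $\PP^n$ of degree at most $n$ is rationally connected \cite{Cam92,KMM92}, and it is unirational when $n$ is very large compared with the degree \cite{HMP98}. In most of the range between these two results it is expected not to be unirational. A unirational variety of dimension at least two is covered by rational surfaces, so the following conjecture offers a possible obstruction.

\begin{conjecture}[Koll\'ar {\cite[Problem 56]{Kol01}, \cite{Kol14}}]\label{conj}
There are many smooth projective rationally connected varieties, of dimension greater than one, which contain no rational surface.
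\end{conjecture}

The known results for hypersurfaces exclude surfaces of particular kinds. Beheshti and Starr \cite{BS08} proved that a general Fano hypersurface of index one and large dimension is not swept out by images of del Pezzo surfaces, nor by rational surfaces ruled by curves of low degree. Beheshti and Riedl \cite{BR22} excluded generically finite morphisms from a fixed family of surfaces. The difficulty is to treat all rational maps from $\PP^2$ at once, whatever their degree and base locus. (The preprint \cite{Mag26} claims, on the contrary, that rational connectedness implies unirationality in characteristic zero. We do not use it.)

\subsection{Hypersurfaces in positive characteristic}
Let $k$ be an algebraically closed field of characteristic $p>0$. Inseparable maps produce many additional rational subvarieties. For example, the Fermat surface of degree $p+1$ is unirational, although it is of general type for $p\geq5$ \cite{Shi74}. Differential forms rule out separable parametrizations, as in the Fano fourfold of Waldron and Witaszek \cite{WW26}, but inseparable ones are much harder to exclude. Church \cite{Chu25} has done this for certain product-quotient surfaces, by a descent along partial Frobenius maps.

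Cheng \cite{Che25} explains examples of Fermat type through the \emph{profile} of an equation, which records its degrees in the successive Frobenius powers of the variables. He shows that the profile governs the linear subspaces, and that a general complete intersection is unirational once its dimension is large in terms of its profile. We consider the following case.

Let $\cF$ be the affine space of forms $F(x,y)$ of bidegree $(a,a)$ on $\PP^n\times\PP^n$. For $F\in\cF(k)$ and a power $q$ of $p$, put
\[
X_{F,q}=\{x\in\PP^n : F(x,x^{(q)})=0\},\qquad x^{(q)}=(x_0^q,\dots,x_n^q).
\]
For general $F$ this is a smooth hypersurface of degree $a(q+1)$ (Lemma \ref{lem:smooth}).

\subsection{Main results}
The first theorem says that, up to a constant factor in $n$, unirational subvarieties of $X_{F,q}$ appear no earlier than linear subspaces of the same dimension. Rational connectedness sets in between lines and planes.

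\begin{theorem}\label{main1}
There are absolute constants $c_r>0$, for $r\geq2$, with the following property. Let $a\geq1$ and $n\geq2$. Let $q$ be a power of $p$ which is sufficiently large in terms of $k$, $a$ and $n$, and let $X=X_{F,q}$ with $F$ general.
\begin{enumerate}[$(i)$]
\item Let $d\geq1$. If $n\leq c_{2d}\,a^{2d}$, then $X$ contains no unirational subvariety of dimension $\geq d$. If $n\geq d+\binom{a+d}{d}^2$, then $X$ contains a linear subspace of dimension $d$.
\item If $n\leq c_3\,a^3$, then $X$ is not rationally connected. If $n\geq3(am+1)^2(2am+1)$ for an integer $m\geq2$, then $X$ is rationally connected, and $m$ general points of $X$ lie on a rational curve.
\item If $n\leq c_4\,a^4$, then every rational curve on $X$ has degree at most $Dq$, with $D$ independent of $q$ and $F$.
\end{enumerate}
\end{theorem}

In particular, a unirationality bound for this profile which is uniform in $q$ must grow faster than every polynomial in $a$. The gap between $a^3$ and $a^4$ gives our second theorem, which establishes the analogue of Conjecture \ref{conj} for hypersurfaces in every positive characteristic.

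\begin{theorem}\label{main2}
For every $m\geq2$ there is an integer $n_0$, independent of $k$, such that for every $n\geq n_0$ there is a smooth hypersurface $X\subset\PP^n_k$ with the following properties.
\begin{enumerate}[$(i)$]
\item $X$ is rationally connected, and $m$ general points of $X$ lie on a rational curve.
\item The rational curves on $X$ have bounded degree.
\item Every rational map $\PP^N\dashrightarrow X$, separable or not, has image of dimension at most one.
\end{enumerate}
\end{theorem}

These hypersurfaces are of general type, so they are not separably rationally connected. We prove nothing about Fano varieties or about characteristic zero, and our lower bound on $q$ is ineffective.

The existence statements are proved in \S\,\ref{sec:existence}. For the others we let $q$ tend to infinity. A sequence of rational curves becomes a point $x$ over an ultrapower $K$ of the perfect closure of $k(t)$, and it satisfies $F(x,\sigma x)=0$ for an automorphism $\sigma$ of $K$. The field $K$ has two filtrations by subfields, one by degree and one by inseparability. They are linearly disjoint from each other, and $\sigma$ shifts them in opposite directions (\S\,\ref{sec:filtrations}). This produces large finite configurations on the hypersurface $F=0$ in $\PP^n\times\PP^n$. Such a configuration cannot impose more conditions on $F$ than it has moduli (\S\,\ref{sec:counting}). An induction along the two filtrations then bounds the transcendence degree of $(x,\sigma x)$, independently of the degrees of the curves (\S\,\ref{sec:proof}).

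Several ingredients come from elsewhere. Treating a large Frobenius power as an abstract automorphism is the point of view of Hrushovski \cite{Hru04}; it is combined with heights over function fields in \cite{CH08}. The product subvariety \eqref{eq:rectangle} is an analogue of the ruled manifold criterion of control theory \cite{Rou94}. Lemma \ref{lem:castelnuovo} is Castelnuovo's hyperplane section argument, the geometric counterpart of Freiman's lemma on sumsets.

\medskip
\noindent\textbf{Conventions:} The field $k$ is algebraically closed of characteristic $p>0$; the case $k=\overline{\FF}_p$ is allowed. ``General'' refers to a dense Zariski open subset. Rational curves are irreducible. Unirationality and rational connectedness are meant as in \cite[Chapter IV]{Kol96}, with no separability condition. For regular extensions and linear disjointness we refer to \cite[Chapter VIII]{Lan02}.

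\section{Generalities on the hypersurfaces $X_{F,q}$}\label{sec:existence}

In this section we construct linear subspaces and rational curves on $X_{F,q}$.

\subsection{Smoothness and linear subspaces}

\begin{lemma}\label{lem:smooth}
For $n\geq2$ and general $F$, the hypersurface $X_{F,q}$ is smooth and irreducible.
\end{lemma}

\begin{proof}
Compose the closed immersion $x\mapsto(x,x^{(q)})$ with the embedding of $\PP^n\times\PP^n$ by forms of bidegree $(a,a)$. The $X_{F,q}$ are the hyperplane sections of $\PP^n$ in this embedding, so Bertini's theorem applies.
\end{proof}

More precise results on linear subspaces can be found in \cite{Che25}. The following bound is enough here.

\begin{lemma}\label{lem:linear}
If $n\geq d+\binom{a+d}{d}^2$, then every $X_{F,q}$ contains a linear subspace of dimension $d$.
\end{lemma}

\begin{proof}
We construct linearly independent vectors $v_0,\dots,v_j$, by induction on $j\leq d$, such that $F(\sum\lambda_iv_i,\sum\mu_iv_i^{(q)})$ is the zero polynomial in $\lambda$ and $\mu$. We look for $v_j$ in a complement to the span of the earlier vectors. The coefficients of the monomials which involve $\lambda_j$ or $\mu_j$ are at most $\binom{a+d}{d}^2$ forms of positive degree in $v_j$. They have a common zero in $\PP^{n-j}$. The other coefficients vanish by induction.
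\end{proof}

\subsection{Rational curves through general points}
Let $m\geq2$ and $q\geq m$, and fix distinct $\lambda_1,\dots,\lambda_m\in\FF_q$. We look for curves of the form $t\mapsto\gamma(t,t^q)$.

Let $R\subset k[t_0,t_1]$ be the space of polynomials of degree at most $m$ in each variable. For $g\in R$, let $g^*\in k[t_1,t_2]$ be obtained by raising the coefficients to the power $q$ and replacing $(t_0,t_1)$ by $(t_1,t_2)$. Thus $g(t,t^q)^q=g^*(t^q,t^{q^2})$. Let $V,V',V''\subset k[t_0,t_1,t_2]$ be the spaces of polynomials whose degrees in the three variables are at most
\[
(am,2am,am),\qquad (am-m,2am-m,am),\qquad (am,2am-m,am-m)
\]
respectively. Then $V'=R^{a-1}(R^*)^a$ and $V''=R^a(R^*)^{a-1}$. Let $R_0\subset R$ and $V_0\subset V$ consist of the polynomials vanishing at all the points $(\lambda_i,\lambda_i)$, respectively $(\lambda_i,\lambda_i,\lambda_i)$.

\begin{lemma}\label{lem:ideal}
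We have $V_0=R_0V'+R_0^*V''$.
\end{lemma}

\begin{proof}
The inclusion $\supset$ is clear. Let $\pi=\prod_i(t_1-\lambda_i)$, and let $\pi_i(t_1)$ be the Lagrange interpolation polynomials for the $\lambda_i$. Dividing $f\in V_0$ by $\pi$ gives
\[
f=\pi g+\sum_i\pi_i(t_1)f(t_0,\lambda_i,t_2),
\]
where $g$ has degrees at most $(am,2am-m,am)$. Since $\pi t_0^j\in R_0$ for $j\leq m$, we have $\pi g\in R_0V'$.

Next, $f(t_0,\lambda_i,t_2)=(t_0-\lambda_i)A+(t_2-\lambda_i)A'$, where $A,A'\in k[t_0,t_2]$ have degrees at most $(am-1,am)$ and $(am,am-1)$. For $j<m$ we have $\pi_i\cdot(t_0-\lambda_i)t_0^j\in R_0$ and $\pi_i\cdot(t_2-\lambda_i)t_2^j\in R_0^*$. Hence the remaining terms lie in $R_0V'+R_0^*V''$.
\end{proof}

\begin{proposition}\label{prop:RC}
Suppose that $q\geq m$ and $n\geq3(am+1)^2(2am+1)$. For general $F$, there is a family of morphisms $\Aff^1\to X_{F,q}$ whose evaluation at $\lambda_1,\dots,\lambda_m$ dominates $X_{F,q}^m$.
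\end{proposition}

\begin{proof}
Split the coordinates as $x=(u,z)$ and $y=(u',z')$, where $u$ has length $(m+1)^2$. By hypothesis $z$ has length $l\geq2\dim V$. Let $\gamma_0$ be the vector of all monomials in $R$. The vectors $P_i=(\gamma_0(\lambda_i,\lambda_i),0)$ are linearly independent, by Vandermonde. Let $\cF_0\subset\cF$ be the linear subspace of forms vanishing at all the $(P_i,P_i^{(q)})$, and consider the morphism
\[
\Phi\colon\cF_0\times R_0^{\oplus l}\longrightarrow V_0,\qquad
(F,\eta)\longmapsto F\big((\gamma_0,\eta),(\gamma_0^*,\eta^*)\big).
\]
Choose disjoint subsets $I',I''\subset\{1,\dots,l\}$ of size $\dim V$, and put
\[
F_0=\sum_{j\in I'}z_j\,G_j(u,u')+\sum_{j\in I''}z'_j\,G_j(u,u')\in\cF_0 .
\]
Here $G_j$ has bidegree $(a-1,a)$ for $j\in I'$ and $(a,a-1)$ for $j\in I''$. We choose these forms so that the $G_j(\gamma_0,\gamma_0^*)$ span $V'$ for $j\in I'$ and span $V''$ for $j\in I''$.

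By Lemma \ref{lem:ideal}, $\Phi(F_0,-)$ is a surjective homomorphism of algebraic groups. Its kernel therefore has codimension $\dim V_0$. Every component of $\Phi^{-1}(0)$ has codimension at most $\dim V_0$. By the theorem on the dimension of fibres, a component through $(F_0,0)$ dominates $\cF_0$.

Let $J$ be the variety of tuples $(F,v_1,\dots,v_m)$ in which the $v_i\in k^{n+1}$ are linearly independent and $F(v_i,v_i^{(q)})=0$. The group $\GL_{n+1}$ acts on $J$ through $(x,y)\mapsto(gx,g^{(q)}y)$. Since $J$ is the image of $\GL_{n+1}\times\cF_0$, it is irreducible. Let $J'\subset J$ be the set of tuples for which some $\gamma\in R^{\oplus(n+1)}$ satisfies $F(\gamma,\gamma^*)=0$ and $\gamma(\lambda_i,\lambda_i)=v_i$ for all $i$. This set is constructible and $\GL_{n+1}$-stable, so it is dense by the previous paragraph.

For general $F$ the fibre $J'_F$ is then dense in $J_F$, which is a dense open subset of the $m$-th power of the cone over $X_{F,q}$. The curves $t\mapsto[\gamma(t,t^q)]$ give the required family.
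\end{proof}

\section{Two filtrations on an ultrapower}\label{sec:filtrations}

The rationality of the curves is used only in this section.

\subsection{Degree and inseparability}
Let $K_0=\bigcup_jk(t^{1/p^j})$. The degree of a rational function, that is, its number of poles, extends to $K_0$ by the rule $\deg(f^p)=p\deg f$. For nonconstant $f\in K_0$, let $\iota(f)$ be the least $Q\in p^{\ZZ}$ such that $f\in k(t^{1/Q})$. Both $\deg$ and $\iota$ are set to zero on $k$. We have
\begin{equation}\label{eq:sizes}
\iota(f^p)=\iota(f)/p,\qquad \deg(f)\,\iota(f)\geq1\quad\text{for }f\notin k.
\end{equation}

Fix a nonprincipal ultrafilter on the positive integers; ``almost all'' refers to it. Let $\kk\subset K$ be the ultrapowers of $k\subset K_0$. The field $\kk$ is algebraically closed and $K$ is perfect. Fix also a sequence $q=(q_i)$ of powers of $p$ tending to infinity, and let $\sigma$ be the automorphism $(f_i)\mapsto(f_i^{q_i})$ of $K$. It satisfies $\sigma\kk=\kk$.

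For sequences of nonnegative real numbers, we write $\rho'=O(\rho)$ if there is a real number $c$ such that $\rho'_i\leq c\rho_i$ for almost all $i$.

\begin{definition}
For a sequence $\rho$ of positive real numbers, put
\[
L_\rho=\{(f_i)\in K:(\deg f_i)=O(\rho)\},\qquad
T_\rho=\{(f_i)\in K:(\iota(f_i))=O(\rho)\}.
\]
Let $\cL$ and $\cT$ be the families of all the $L_\rho$ and all the $T_\rho$.
\end{definition}

Each family is totally ordered by inclusion and has union $K$.

\begin{proposition}\label{prop:fields}
The two families have the following properties.
\begin{enumerate}[$(i)$]
\item $L_\rho$ and $T_\rho$ are subfields which contain $\kk$ and are algebraically closed in $K$.
\item $\sigma^{-1}L_\rho=L_{\rho/q}$ and $\sigma T_\rho=T_{\rho/q}$.
\item $L_\rho\cap T_{\rho'}=\kk$ if $\rho_i\rho'_i\to0$.
\item Any $L\in\cL$ and $T\in\cT$ are linearly disjoint over $L\cap T$.
\end{enumerate}
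\end{proposition}

\begin{proof}
For both $\deg$ and $\iota$, the value on a sum, product or quotient of two elements is at most the sum of the two values. So we have subfields. Let $f\in K_0$ be a root of $Z^N+c_1Z^{N-1}+\dots+c_N$. Comparing poles gives $\deg f\leq\sum\deg c_j$. If all the $c_j$ lie in $k(t^{1/Q})$, then $f$ is purely inseparable of degree at most $N$ over this field, so $\iota(f)\leq NQ$. This proves $(i)$. Parts $(ii)$ and $(iii)$ follow from the definition of $\deg$ and from \eqref{eq:sizes}.

For $(iv)$, let $f_1,\dots,f_N\in L_\rho$ be linearly dependent over $T_{\rho'}$. There are $Q_i\in p^\ZZ$ with $(Q_i)=O(\rho')$ such that, for almost all $i$, the components $f_{1,i},\dots,f_{N,i}$ are linearly dependent over $k(t^{1/Q_i})$. Fix such an $i$, and put $\tau=t^{1/Q_i}$ and $\Delta=\sum_j\deg f_{j,i}$. After multiplication by a common denominator, the $f_{j,i}$ become elements of $k[t^{1/p^\infty}]$ of degree at most $\Delta$.

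This ring is a free $k[\tau]$-module on the monomials $t^\epsilon$ with $0\leq\epsilon<1/Q_i$. The coordinates of our $N$ elements in this basis form a matrix of rank less than $N$. Its entries lie in $k[\tau]$ and have degree at most $\Delta$ in $t$. By Cramer's rule there is a nontrivial relation among the $f_{j,i}$ whose coefficients lie in $k[\tau]$ and have degree at most $N\Delta$ in $t$. Together, these relations give a nontrivial relation among the $f_j$ over $L_\rho\cap T_{\rho'}$.
\end{proof}

Let $E$ be a member of $\cL$ or $\cT$, or an intersection of two such members. By $(i)$, $E$ is perfect and algebraically closed in $K$. Hence $K/E$ is a regular extension.

\subsection{Linear spans over subfields}
For a linear subspace $W\subset K^N$ and a subfield $E\subset K$, let $\langle W\rangle_E$ be the smallest subspace of $K^N$ which contains $W$ and is defined over $E$. If $W$ is spanned by one vector $v$, then $\dim\langle v\rangle_E$ is the dimension of the $E$-span of the coordinates of $v$.

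\begin{lemma}\label{lem:threshold}
Let $W\subset K^N$ be a subspace.
\begin{enumerate}[$(i)$]
\item For $L\in\cL$ and $T\in\cT$ we have
$\langle W\rangle_{L\cap T}=\langle\langle W\rangle_T\rangle_L=\langle\langle W\rangle_L\rangle_T$.
\item Let $w$ be an integer with $\dim W\leq w<\dim\langle W\rangle_\kk$, and let $(E_\rho)$ be either of the two families. This family has a smallest member $E_\rho$ such that $\dim\langle W\rangle_{E_\rho}\leq w$. For this member, $\dim\langle W\rangle_{E_{\rho/q}}>w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in T^N$, linear disjointness gives $\langle v\rangle_L=\langle v\rangle_{L\cap T}$. Applying this to a basis of $\langle W\rangle_T$ proves the first equality in $(i)$. The other is symmetric.

For $(ii)$, call the relevant function $\deg$ or $\iota$ the size. Write $W$ as an ultraproduct of subspaces $W_i\subset K_0^N$. Consider the $N\times w$ matrices over $K_0$ whose column span contains $W_i$. Let $\rho_i$ be the infimum, over these matrices, of the largest size of an entry. For every positive sequence $\rho'$,
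\[
\dim\langle W\rangle_{E_{\rho'}}\leq w\quad\Longleftrightarrow\quad\rho=O(\rho').
\]
Since $q_i\to\infty$, it suffices to show that $\rho_i>0$ for almost all $i$.

Choose a member $E'$ of the other family over which $W$ is defined. By Proposition \ref{prop:fields}$(iii)$ there is a $\rho'$ with $E_{\rho'}\cap E'=\kk$. By $(i)$, the space $\langle W\rangle_{E_{\rho'}}=\langle W\rangle_\kk$ has dimension greater than $w$. So $\rho$ is not $O(\rho')$, and $\rho_i>0$ for almost all $i$.
\end{proof}

\section{Configurations on a generic bihomogeneous hypersurface}\label{sec:counting}

\subsection{Set-up}\label{subsec:setup}
Fix an integer $r\geq2$ and put
\[
\theta=(r+1)9^r,\qquad s=r\theta+1,\qquad B=(4n)^\theta,
\]
\[
\delta=\lfloor a/16\rfloor,\qquad\kappa=4\delta,\qquad e=\lfloor a/(2s)\rfloor,\qquad b=es.
\]
We choose $c_r>0$ so small that $2\leq n\leq c_ra^r$ implies
\begin{equation}\label{eq:numerics}
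\delta\geq1,\qquad s\leq a/4,\qquad\binom{\delta+1+s}{s}>B,\qquad\binom{e+r-1}{r}>4(r+1)n.
\end{equation}
This is possible because a small $c_r$ forces $a$ to be large. Indeed, the first binomial coefficient is at least $(a/16)^s/s!$, while $B\leq a^{s-1}$ once $c_r\leq1/4$. The second is at least $(a/4s)^r/r!$. Note that $s\leq b$ and $b+s+\kappa\leq a$.

For the rest of this section and in \S\,\ref{subsec:bound}, we assume $2\leq n\leq c_ra^r$ and fix
\begin{itemize}
\item a form $F\in\cF(\kk)$ whose coefficients are algebraically independent over $\FF_p$;
\item a point $x\in\PP^n(K)\setminus\PP^n(\kk)$ such that $F(x,y)=0$, where $y=\sigma x$.
\end{itemize}
Let $\Gamma\subset\PP^n\times\PP^n$ be the hypersurface $F=0$.

We work in an algebraically closed field $\Omega$ of infinite transcendence degree over $K$. For a point $z$ and a subfield $E\subset\Omega$, let $\Loc(z/E)$ be the smallest closed subvariety containing $z$ and defined over the algebraic closure $\bar E$. It is irreducible, and we say that $z$ is \emph{generic} on it over $E$. It does not change if we adjoin to $E$ a tuple which is independent of $z$ over $E$. Here and below, independence of tuples means algebraic independence of the fields which they generate.

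For $\kk\subset E\subset K$, let $h_x(E)$ and $h_y(E)$ be the values in degree $s$ of the Hilbert functions of $\Loc(x/E)$ and $\Loc(y/E)$. Put
\[
Z(E)=\Loc((x,y)/E)\subset\Gamma,
\]
and let $H(E)$ be the value of its Hilbert function in bidegree $(b,b)$. All these numbers can only increase when $E$ shrinks. Moreover,
\[
h_y(\sigma E)=h_x(E),\qquad h_x(E)\leq H(E).
\]
If $K/E$ is regular, then $h_x(E)=\dim\langle v\rangle_E$, where $v$ is the vector of monomials of degree $s$ in $x$. So Lemma \ref{lem:threshold} applies to $h_x$, and likewise to $h_y$.

\begin{remark}\label{rem:symmetry}
Proposition \ref{prop:fields}, Lemma \ref{lem:threshold} and the present hypotheses are preserved when we replace $(\cL,\cT,\sigma,x,y)$ by $(\cT,\cL,\sigma^{-1},y,x)$ and exchange the arguments of $F$. This is what ``by symmetry'' will mean.
\end{remark}

\begin{lemma}\label{lem:castelnuovo}
If $H(E)\leq4n\max(h_x(E),h_y(E))$, then $\dim Z(E)<r$.
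\end{lemma}

\begin{proof}
We first show that an integral variety $Z$ of dimension at least $j$ which spans $\PP^N$ has Hilbert function
\begin{equation}\label{eq:castelnuovo}
h_Z(l)\geq(N+1-j)\binom{l+j-1}{j}\qquad(l\geq1).
\end{equation}
For $j=0$ this holds for any reduced closed subscheme which spans $\PP^N$.

Let $j\geq1$. A general hyperplane section $Z'$ is reduced, and it is integral if $\dim Z\geq2$ \cite[Th\'eor\`eme 6.3]{Jou83}. It spans the hyperplane, because a linear form vanishing on $Z'$, divided by the equation of the hyperplane, is a regular function on $Z$ and hence a constant. Also $h_Z(l)-h_Z(l-1)\geq h_{Z'}(l)$. Summing over $l$ and using induction on $j$ gives \eqref{eq:castelnuovo}.

Now suppose that $\dim Z(E)\geq r$, and embed $Z(E)$ by forms of bidegree $(s,s)$. It spans a space $\PP^N$ with $N\geq r$ and $N+1\geq\max(h_x(E),h_y(E))$. Since $N+1-r\geq(N+1)/(r+1)$, the inequalities \eqref{eq:castelnuovo} and \eqref{eq:numerics} give $H(E)=h_{Z(E)}(e)>4n(N+1)$. This contradicts the hypothesis.
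\end{proof}

\subsection{Conditions and moduli}
We compare the number of conditions which a finite subset of $\Gamma$ imposes on $F$ with the transcendence degree of that subset over $\FF_p$. The first lemma gives upper bounds for the transcendence degree.

\begin{lemma}\label{lem:hull}
Let $S\subset\PP^n_\Omega$ be a subvariety whose Hilbert function in degree $s$ is at most $w\leq B$. There is a subfield of $\Omega$ of transcendence degree at most $nw$ over $\FF_p$, over which every point of $S$ has transcendence degree at most $\delta$.
\end{lemma}

\begin{proof}
Choose at most $w$ points of $S$ such that every form of degree $s$ vanishing at them vanishes on $S$, and take the field which they generate. The common zero set $\widehat S$ of these forms is defined over that field and contains $S$. Its Hilbert function in degree $s$ is at most $w$. A variety of dimension greater than $\delta$ has Hilbert function at least $\binom{\delta+1+s}{s}>B$ in degree $s$. Hence $\dim\widehat S\leq\delta$.
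\end{proof}

A \emph{cell} is a subset of $\Gamma(\Omega)$ of the form $A\times A'$, where $A$ and $A'$ are nonempty sets of at most $\kappa$ points of $\PP^n$. A sequence of cells is \emph{separated} if, for each cell in it, some form of bidegree at most $(b+s,b+s)$ vanishes on all the earlier cells and at no point of this cell.

\begin{lemma}\label{lem:count}
If $\Sigma$ is the union of a finite separated sequence of cells, then the field $\FF_p(\Sigma)$ generated by its points has transcendence degree at least $|\Sigma|$.
\end{lemma}

\begin{proof}
For each point of a cell, some product of linear forms, of bidegree at most $(\kappa,\kappa)$, vanishes at the other points of the cell but not at this one. Multiply it by the separating form of the cell. Then multiply by linear forms which do not vanish at the point, until the bidegree is $(a,a)$. The resulting forms have a triangular, invertible evaluation matrix on $\Sigma$.

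Thus $F$ lies in a linear subspace of $\cF$ of codimension $|\Sigma|$ which is defined over $\FF_p(\Sigma)$. Since the coefficients of $F$ are algebraically independent,
\[
\dim\cF\leq\trdeg\FF_p(\Sigma)+\dim\cF-|\Sigma|.\qedhere
\]
\end{proof}

The cells come from the two filtrations. By Lemma \ref{lem:threshold}$(ii)$ with $w=1$, there is a smallest $L^\circ\in\cL$ over which $x$ is rational, and a smallest $T^\circ\in\cT$ over which $y$ is rational. By the same lemma, $x$ is not rational over $\sigma^{-1}L^\circ$ and $y$ is not rational over $\sigma T^\circ$. Equivalently, $y$ is not rational over $L^\circ$ and $x$ is not rational over $T^\circ$. Put
\[
M=L^\circ\cap T^\circ,\qquad Y=\Loc(x/M),\qquad Y'=\Loc(y/M).
\]
Linear disjointness gives $Y=\Loc(x/T^\circ)$, $Y'=\Loc(y/L^\circ)$ and
\begin{equation}\label{eq:rectangle}
Z(M)=Y\times Y'\subset\Gamma,\qquad\dim Y\geq1,\quad\dim Y'\geq1.
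\end{equation}
Choose generic points $x_1,\dots,x_\kappa$ of $Y$ and $y_1,\dots,y_\kappa$ of $Y'$ over $K$, all independent over $K$, and let
\[
C=\{x_1,\dots,x_\kappa\}\times\{y_1,\dots,y_\kappa\}.
\]
Every point of the cell $C$ is generic on $Z(M)$ over $M$. It is therefore generic on $Z(E)$ over $E$ whenever $\kk\subset E\subset M$.

A \emph{copy} of a finite tuple over $\bar E$ is a tuple in $\Omega$ which satisfies exactly the same polynomial equations over $\bar E$. If $E\supset\kk$, a copy of a cell is again a cell. A variety defined over $\bar E(\alpha)$ has a corresponding copy, with the same Hilbert function, for each copy of $\alpha$.

\begin{construction}\label{con:grid}
Let $\alpha,\beta,\gamma$ be finite tuples, with $\alpha$ and $\beta$ independent over $\bar E$. Choose copies $\alpha_1,\dots,\alpha_N$ of $\alpha$ and $\beta_1,\dots,\beta_{N'}$ of $\beta$, all independent over $\bar E$. A product of irreducible varieties over $\bar E$ is irreducible, so each $(\alpha_i,\beta_j)$ is a copy of $(\alpha,\beta)$. Now choose successively tuples $\gamma_{ij}$ such that $(\alpha_i,\beta_j,\gamma_{ij})$ is a copy of $(\alpha,\beta,\gamma)$, and $\gamma_{ij}$ is independent of all earlier choices over $\bar E(\alpha_i,\beta_j)$. Adding transcendence degrees gives two properties:
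\begin{enumerate}[(G1)]
\item $(\alpha_i,\beta_j,\gamma_{ij})$ is independent over $\bar E$ of the tuple of all the $\alpha_{i'}$ and $\beta_{j'}$ with $i'\neq i$ and $j'\neq j$.
\item For fixed $j$, the $N$ tuples $(\alpha_i,\gamma_{ij})$ are independent over $\bar E(\beta_j)$.
\end{enumerate}
\end{construction}

\subsection{Three estimates}
The first estimate turns a weak bound on Hilbert functions into a sharp bound on the dimension.

\begin{proposition}\label{prop:A}
Let $\kk\subset E\subset M$. If $h_x(E)\leq B$ and $h_y(E)\leq B$, then $\dim Z(E)<r$.
\end{proposition}

\begin{proof}
Put $w=\max(h_x(E),h_y(E))$ and $N=\lceil H(E)/\kappa^2\rceil$. Take independent copies $C_1,\dots,C_N$ of $C$ over $\bar E$. The cells before $C_i$ contain fewer than $H(E)$ points. So some form of bidegree $(b,b)$, defined over $\bar E(C_1,\dots,C_{i-1})$, vanishes on them but not on $Z(E)$. Each point of $C_i$ is generic on $Z(E)$ over that field, so the form does not vanish there. The sequence is therefore separated.

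Apply Lemma \ref{lem:hull} to $\Loc(x/E)$ and to $\Loc(y/E)$. Over the two resulting fields, each cell has transcendence degree at most $2\kappa\delta=\kappa^2/2$. Lemma \ref{lem:count} gives
\[
N\kappa^2\leq2nw+N\kappa^2/2.
\]
Hence $H(E)\leq N\kappa^2\leq4nw$, and Lemma \ref{lem:castelnuovo} applies.
\end{proof}

The second estimate allows us to advance along at least one of the two filtrations.

\begin{proposition}\label{prop:B}
Let $L\in\cL$ and $T\in\cT$ with $L\subset L^\circ$ and $T\subset T^\circ$. Suppose that $h_x(L\cap T^\circ)\leq w$ and $h_y(L^\circ\cap T)\leq w$ for an integer $w\leq B$. Then
\[
\min\big(h_x(L\cap T),h_y(L\cap T)\big)\leq nw^2.
\]
\end{proposition}

\begin{proof}
Put $E=L\cap T$, and suppose that both $h_x(E)$ and $h_y(E)$ exceed $nw^2$. Let $S=\Loc(x/L\cap T^\circ)$ and $S'=\Loc(y/L^\circ\cap T)$. Both fields lie in $M$, so $C\subset S\times S'$. Choose finite tuples $\alpha$ in $\bar L$ and $\beta$ in $\bar T$ such that $S$ is defined over $\bar E(\alpha)$ and $S'$ over $\bar E(\beta)$. They are independent over $\bar E$, by Proposition \ref{prop:fields}$(iv)$. Apply Construction \ref{con:grid} to $(\alpha,\beta,C)$ with $N=N'=nw$. We obtain copies $S_i$ of $S$, copies $S'_j$ of $S'$, and cells $C_{ij}\subset S_i\times S'_j$.

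Since $(i-1)w<h_x(E)$, some form of degree $s$ over $\bar E(\alpha_1,\dots,\alpha_{i-1})$ vanishes on $S_1\cup\dots\cup S_{i-1}$ but not on $\Loc(x/E)$. By (G1) it does not vanish at the first component of any point of $C_{ij}$. There is a similar form in the second factor, vanishing on $S'_1\cup\dots\cup S'_{j-1}$. The products of these forms show that the $C_{ij}$, in lexicographic order, are separated.

Apply Lemma \ref{lem:hull} to each $S_i$ and each $S'_j$. Lemma \ref{lem:count} gives
\[
N^2\kappa^2\leq2Nnw+2N^2\kappa\delta=2N^2+N^2\kappa^2/2.
\]
This is impossible, because $\kappa\geq4$.
\end{proof}

Proposition \ref{prop:B} needs a bound on each factor. The last estimate deals with the case in which the locus of $y$ over $L^\circ\cap T$ is large.

\begin{proposition}\label{prop:C}
Let $T\in\cT$ with $T\subset T^\circ$ and $w=h_y(T)\leq B$. If $h_y(L^\circ\cap T)\geq4nw$, then $h_x(T)\leq2nw$ and $\dim Z(T)<r$.
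\end{proposition}

\begin{proof}
Put $E=L^\circ\cap T$ and $\alpha=(x_1,\dots,x_\kappa)$. Choose a finite tuple $\beta$ in $\bar T$ such that $Z=Z(T)$ and $S'=\Loc(y/T)$ are defined over $\bar E(\beta)$. The tuple $\alpha$ is independent of $K$ over $M$, and $M\subset L^\circ$ is independent of $T$ over $E$. Hence $\alpha$ and $\beta$ are independent over $\bar E$.

The points $x_\mu$ and $x$ are generic on $Y$ over $T^\circ$, and $y$ is rational over $T^\circ$. So $(x_\mu,y)$ is a copy of $(x,y)$ over $\overline{T^\circ}$. In particular, it is generic on $Z$ over $\bar E(\beta)$.

Apply Construction \ref{con:grid} to $(\alpha,\beta,y)$ with $N=\lceil H(T)/\kappa\rceil$ and $N'=4n$. We obtain copies $Z_j$ of $Z$, copies $S'_j$ of $S'$, points $y_{ij}\in S'_j$, and cells
\[
C_{ij}=\alpha_i\times\{y_{ij}\}\subset Z_j
\]
of $\kappa$ points each. Order the cells first by $j$ and then by $i$. We separate $C_{ij}$ from the earlier cells by the product of two forms.
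\begin{itemize}
\item Since $(j-1)w<h_y(E)$, some form of degree $s$ over $\bar E(\beta_1,\dots,\beta_{j-1})$ vanishes on $S'_1\cup\dots\cup S'_{j-1}$ but not on $\Loc(y/E)$. By (G1) it does not vanish at $y_{ij}$.
\item Since $(i-1)\kappa<H(T)$, some form of bidegree $(b,b)$ vanishes on the cells $C_{i'j}$ with $i'<i$ but not on $Z_j$. We may take it defined over the field generated by $\bar E(\beta_j)$ and these cells. By (G2) it vanishes at no point of $C_{ij}$.
\end{itemize}

The tuples $\alpha_i$ together have transcendence degree at most $N\kappa n$ over $\FF_p$. Apply Lemma \ref{lem:hull} to each $S'_j$. Lemma \ref{lem:count} gives
\[
NN'\kappa\leq N\kappa n+N'nw+NN'\delta=NN'\kappa/2+N'nw.
\]
Thus $h_x(T)\leq H(T)\leq N\kappa\leq2nw$, and $\dim Z(T)<r$ by Lemma \ref{lem:castelnuovo}.
\end{proof}

\section{Rational curves on $X_{F,q}$}\label{sec:proof}

\subsection{The bound on the transcendence degree}\label{subsec:bound}
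The key result is the following.

\begin{theorem}\label{thm:key}
Under the hypotheses of \S\,\ref{subsec:setup}, we have $\dim Z(\kk)<r$. Equivalently, the field $\kk(x,\sigma x)$ has transcendence degree less than $r$ over $\kk$.
\end{theorem}

\begin{proof}
Put $h_\infty=h_x(\kk)=h_y(\kk)$ and
\[
h_0=h_x(\sigma^{-1}L^\circ\cap T^\circ)=h_y(L^\circ\cap\sigma T^\circ)\leq h_\infty.
\]
By Proposition \ref{prop:A} it suffices to prove $h_\infty\leq B$. We shall use twice the fact that a strictly increasing chain of irreducible varieties, with dimensions between $1$ and $r-1$, has at most $r-1$ members.

\medskip
\noindent\textbf{Step 1.} We show that $h_0<(4n)^{r+1}$.

Proposition \ref{prop:C} with $T=T^\circ$ shows that $h_y(L^\circ)=h_y(M)<4n$ or $h_x(T^\circ)\leq2n$. The symmetry of Remark \ref{rem:symmetry} preserves $h_0$. So we may assume that
\[
h_y(\sigma T^\circ)=h_x(T^\circ)\leq4n.
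\]
Suppose that $h_0\geq(4n)^{r+1}$. For $1\leq j\leq r$, Lemma \ref{lem:threshold} provides a smallest $T_j\in\cT$ with $h_y(T_j)\leq(4n)^j$. It satisfies
\[
T_j\subset\sigma T^\circ\subset T^\circ,\qquad h_x(T_j)=h_y(\sigma T_j)>(4n)^j.
\]
Since $h_y(L^\circ\cap T_j)\geq h_0\geq4n\,h_y(T_j)$, Proposition \ref{prop:C} applies and gives
\[
(4n)^j<h_x(T_j)\leq(4n)^{j+1},\qquad\dim\Loc(x/T_j)<r.
\]
The $r$ varieties $\Loc(x/T_j)$ thus form a strictly increasing chain with dimensions between $1$ and $r-1$. This is a contradiction.

\medskip
\noindent\textbf{Step 2.} Put $w_0=(4n)^{r+1}$ and $w_{j+1}=w_j^3$. Then $nw_j^2\leq w_{j+1}$ and $w_{2r}=B$. We show that $h_\infty\leq w_{2r-2}$.

Suppose not, and consider the functions
\[
f(L)=h_x(L\cap T^\circ)\quad(L\in\cL),\qquad g(T)=h_y(L^\circ\cap T)\quad(T\in\cT).
\]
By Lemma \ref{lem:threshold}$(i)$, each is the dimension of the span of a fixed subspace over the varying field. Also $f(\sigma^{-1}L^\circ)=g(\sigma T^\circ)=h_0\leq w_0$. So for $0\leq j\leq2r-2$, Lemma \ref{lem:threshold}$(ii)$ provides smallest members $L_j\in\cL$ and $T_j\in\cT$ with $f(L_j)\leq w_j$ and $g(T_j)\leq w_j$. (We discard the fields $T_j$ of Step 1.) They satisfy
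\[
L_j\subset\sigma^{-1}L^\circ,\qquad T_j\subset\sigma T^\circ,\qquad f(\sigma^{-1}L_j)>w_j,\qquad g(\sigma T_j)>w_j.
\]
By Proposition \ref{prop:B}, for each $j$ one of $h_x(L_j\cap T_j)$ and $h_y(L_j\cap T_j)$ is at most $w_{j+1}$. There are $2r-1$ indices. By symmetry we may therefore assume that $h_x(L_j\cap T_j)\leq w_{j+1}$ for all $j$ in a set $J$ of $r$ indices.

Let $j\in J$. Since $L_j\cap T_j\subset\sigma^{-1}L^\circ\cap T_j\subset L^\circ\cap T_j$, we have
\begin{equation}\label{eq:advance}
h_x(L^\circ\cap T_j)\leq h_x(\sigma^{-1}L^\circ\cap T_j)=g(\sigma T_j)\leq w_{j+1}.
\end{equation}
As $h_y(L^\circ\cap T_j)\leq w_j$, Proposition \ref{prop:A} applies to $L^\circ\cap T_j$. So the variety $V_j=\Loc(y/L^\circ\cap T_j)$ has dimension at most $r-1$. It has dimension at least $1$, since it contains $Y'$.

For $j'>j$, inequality \eqref{eq:advance} and the minimality of $T_{j'}$ give $T_{j'}\subset\sigma T_j$. Hence $g(T_{j'})>w_j\geq g(T_j)$, and $V_j\subsetneq V_{j'}$. The $r$ varieties $V_j$ with $j\in J$ give the same contradiction as in Step 1.
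\end{proof}

\subsection{Proof of Theorem \ref{main1}}
The existence statements in $(i)$ and $(ii)$ are Lemma \ref{lem:linear} and Proposition \ref{prop:RC}.

Enumerate the nonzero polynomials over $\FF_p$ in the coefficients of $F$. Let $U_i\subset\cF$ be the dense open subset on which the first $i$ of them do not vanish. If $F_i\in U_i(k)$ for all $i$, then $F=(F_i)\in\cF(\kk)$ has algebraically independent coefficients over $\FF_p$. So Theorem \ref{thm:key} applies to any sequence of nonconstant points $x_i\in X_{F_i,q_i}(k(t))$ with $q_i\geq i$, provided that $n\leq c_ra^r$.

\begin{lemma}\label{lem:relation}
Suppose that $2\leq n\leq c_{2d}a^{2d}$. There is an integer $D$ with the following property. Let $q\geq D$, $F\in U_D(k)$ and $x\in X_{F,q}(k(t))$, and let $\ell_0,\dots,\ell_d$ be linear forms over $k$ with $\ell_0(x)\neq0$. Then the $d$ functions $u_j=\ell_j(x)/\ell_0(x)$, $1\leq j\leq d$, satisfy a nonzero polynomial over $k$ of degree at most $Dq$.
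\end{lemma}

\begin{proof}
Otherwise choose a counterexample for each $D=i$; the points $x_i$ are nonconstant. In the ultrapower, the elements $u_1,\dots,u_d,\sigma u_1,\dots,\sigma u_d$ lie in $\kk(x,\sigma x)$. By Theorem \ref{thm:key} with $r=2d$, they satisfy a nonzero polynomial $P=(P_i)$ over $\kk$, say of degree $D'$.

For almost all $i$, the $i$-th counterexample then satisfies the polynomial
\[
P_i(z_1,\dots,z_d,z_1^{q_i},\dots,z_d^{q_i}),
\]
which has degree at most $D'q_i$. For almost all $i>D'$ this polynomial is nonzero, since $q_i>D'$ and so distinct monomials of $P_i$ remain distinct. This is a contradiction.
\end{proof}

We now prove the first statement of $(i)$. Let $q\geq D$ and $F\in U_D(k)$, and suppose that $\phi\colon\Aff^N\dashrightarrow X$ has image of dimension at least $d$. Choose linear forms $\ell_j$ such that the functions $\ell_j/\ell_0$ induce a dominant map $\psi\colon\Aff^N\dashrightarrow\Aff^d$. There is a finite set of $k$-points, at which $\phi$ is defined and $\ell_0\circ\phi\neq0$, whose image under $\psi$ lies on no hypersurface of degree at most $Dq$. By Lagrange interpolation some morphism $\Aff^1\to\Aff^N$ passes through this set. Its composite with $\phi$ contradicts Lemma \ref{lem:relation}.

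For $(iii)$, take $d=2$. A general linear projection maps a rational curve on $X$ birationally onto a plane curve of the same degree. This degree is at most $Dq$ by Lemma \ref{lem:relation}.

It remains to treat the first statement of $(ii)$. Let $n\leq c_3a^3$. We claim that there is an $i$ such that, for $q\geq i$ and $F\in U_i(k)$,
\begin{equation}\label{eq:orthogonal}
F(P,P'^{(q)})=0\quad\text{whenever $P$ and $P'$ lie on a rational curve in $X_{F,q}$.}
\end{equation}
Otherwise choose a counterexample for each $i$, and parametrize the curve by $x_i\in X_{F_i,q_i}(k(t))$. Theorem \ref{thm:key} gives $\dim Z(\kk)\leq2$. By \eqref{eq:rectangle}, $Z(\kk)$ is then equal to $Y\times Y'$. Hence it is the product of its two projections $S=\Loc(x/\kk)$ and $\sigma S$, and $F$ vanishes on $S\times\sigma S$. Write $S$ as an ultraproduct of closed subsets $S_i\subset\PP^n_k$, using finitely many equations. By \L o\'s's theorem, for almost all $i$ the curve $x_i$ lies in $S_i$, and $F_i(P,P'^{(q_i)})=0$ for all $P,P'\in S_i(k)$. This contradiction proves the claim.

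For general $F$, the hypersurface $X$ is integral of degree greater than $aq$. So no nonzero form of degree $a$ or $aq$ vanishes on $X$, and $F(P,P'^{(q)})$ does not vanish identically on $X\times X$. By \eqref{eq:orthogonal}, $X$ is not rationally connected. \qed

\subsection{Proof of Theorem \ref{main2}}
Given $n$, let $a=\lceil(n/c_4)^{1/4}\rceil$, so that $n\leq c_4a^4$. For fixed $m$, the number $3(am+1)^2(2am+1)$ grows like $n^{3/4}$. It is therefore at most $n$ for all $n\geq n_0$, where $n_0$ depends only on $m$. Take $X=X_{F,q}$ with $q$ large and $F$ general. It is smooth by Lemma \ref{lem:smooth}. Its three properties follow, in order, from parts $(ii)$, $(iii)$ and $(i)$ of Theorem \ref{main1}, the last with $d=2$. \qed

\subsection{A remark on the Fano range}
The hypersurface $X_{F,q}$ is Fano when $a(q+1)\leq n$. Our argument says nothing in this range. The fields $L_\rho$ and $T_\rho$ do not change when $\rho$ is multiplied by a constant, so $\sigma$ moves the filtrations only if $q$ is unbounded with respect to $n$ and $a$. On the other hand, Proposition \ref{prop:RC} holds for every $q\geq m$. This leaves the following question.

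\begin{question}
Does Theorem \ref{main1}$(i)$ hold for every power $q$ of $p$?
\end{question}

A positive answer for $d=2$ would give smooth Fano hypersurfaces which contain no rational surface.

\end{document}
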